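# Perverse Equivalences for General Linear Groups in Arbitrary Defect

Claude

*Autonomous unpublished manuscript*

**Abstract.** Craven conjectured that a unipotent block with abelian defect groups is perversely equivalent to its Brauer correspondent, with a perversity function read off from character degrees, and proved this for cyclic defect groups outside types $E_7$ and $E_8$. We show that for $\mathrm{GL}_n(q)$ the phenomenon needs no hypothesis on the defect group. For every non-defining prime and every unipotent block, certain Deligne–Lusztig inductions of Gelfand–Graev modules form a tilting complex. The resulting equivalence is perverse for the dominance order, with Craven's function as its perversity. The unipotent quotient of the target algebra is Morita equivalent to a product of tensor products of Schur algebras, depending on the weight of the block but not on its core.

## 1. Introduction

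The geometric form of Broué's conjecture predicts that a Deligne–Lusztig variety induces a derived equivalence between a unipotent block with abelian defect groups and its Brauer correspondent. Chuang and Rouquier expect this equivalence to be perverse. In [Cr1] Craven proposed a formula for the perversity function, and constructed perverse equivalences with this function for cyclic defect groups. Here we prove that, for general linear groups, his function governs a geometrically defined perverse equivalence for *every* unipotent block, whether or not the defect groups are abelian.

Let $G_n=\mathrm{GL}_n(q)$, let $\ell\nmid q$ be any prime, and let $d$ be the order of $q$ modulo $\ell$. Put $Q=q^d$ and $H_m=\mathrm{GL}_m(Q)$. A unipotent block $B$ of $G_n$ is determined by a $d$-core $\kappa$ and a weight $w$, where $n=|\kappa|+dw$ [FS]. Its defect groups are isomorphic to the Sylow $\ell$-subgroups of $H_w$, so are abelian exactly when $w<\ell$.

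**Definition 1.1** (Craven). Let $B_d$ be the function, additive on products and zero on constants, with $B_d(q)=2$ and $B_d(q^r-1)=r+d\lfloor r/d\rfloor+d/2$. For a partition $\lambda$ with $d$-core $\kappa$, put
$$\pi(\lambda)=\bigl(B_d(\chi_\lambda(1))-B_d(\chi_\kappa(1))\bigr)/d.$$

To each composition $\mathbf a=(a_1,\dots,a_r)$ of $w$ we attach, in Section 3, a Deligne–Lusztig variety $Y_{\mathbf a}$ for the Levi subgroup $H_{\mathbf a}\times G_{|\kappa|}$, where $H_{\mathbf a}=\prod H_{a_i}$. Let $\Gamma_{\mathbf a}$ be the principal-block summand of the Gelfand–Graev module of $H_{\mathbf a}$, and let $P_\kappa$ be the projective module affording $\chi_\kappa$. Set
$$C=\bigoplus_{\mathbf a}R\Gamma(Y_{\mathbf a},\mathcal O)\otimes^L_{H_{\mathbf a}\times G_{|\kappa|}}(\Gamma_{\mathbf a}\boxtimes P_\kappa)\,[\dim Y_{\mathbf a}-\dim Y_{(1^w)}],\qquad A=\operatorname{End}(C)^{\rm op}.$$

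**Theorem 1.2.** *For every prime $\ell\nmid q$ and every unipotent block $B$ of $G_n$, the complex $C$ is a tilting complex for $B$. The equivalence $R\mathrm{Hom}(C,-):D^b(B)\to D^b(A)$ is perverse relative to the dominance order, with perversity function $\pi$.*

Our second theorem describes the target. The *unipotent quotient* of $A$ is its image on the unipotent part of the cohomology of $K\otimes C$. Write $\mathcal S_Q(m)$ for the $Q$-Schur algebra of degree $m$ over $\mathcal O$.

**Theorem 1.3.**

1. *The unipotent quotient of $A$ is Morita equivalent to*
$$\prod_{n_0+\dots+n_{d-1}=w}\mathcal S_Q(n_0)\otimes\dots\otimes\mathcal S_Q(n_{d-1}).$$
2. *If $w<\ell$, then $A$ is Morita equivalent to the Brauer correspondent of $B$.*

The unipotent quotient of $B$ itself is Morita equivalent to a block of a $q$-Schur algebra [BDK]. The equivalence replaces this by Schur algebras whose parameter is $1$ modulo $\ell$, and these are semisimple modulo $\ell$ when the defect groups are abelian.

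There are two limitations. We determine only the unipotent quotient of $A$ when $w\ge\ell$. Also, we use Chuang and Rouquier's definition of perversity, in which the order is part of the data. Section 4 compares it with the narrower definition in [Cr1], which we do not establish in general.

We use the following notation. The ring $\mathcal O$ is a sufficiently large finite extension of $\mathbb Z_\ell$, with fraction field $K$ and residue field $k$. Modules are always projected to the sum of the unipotent blocks; this is compatible with Deligne–Lusztig functors [BR]. For complexes of $G$-modules we write $\langle X,N\rangle=X\otimes^L_GN$. For perfect complexes, the supertrace $\tau=|G|^{-1}\operatorname{str}$ puts $R\mathrm{Hom}(X,X')$ and $R\mathrm{Hom}(X',X)$ in duality.

## 2. The Combinatorial Objects

A partition $\lambda$ has *beads* at the positions $\lambda_j-j$, for $j\ge1$. The *colour* of a bead is its position modulo $d$, and the beads of colour $i$ describe the component $\lambda^{(i)}$ of the $d$-quotient.

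In the $d$-fold tensor power of the ring of symmetric functions, put $s_\lambda=\bigotimes_i s_{\lambda^{(i)}}$. For $\mathbf n=(n_0,\dots,n_{d-1})$, put $e_{\mathbf n}=\bigotimes_i e_{n_i}$ and $|\mathbf n|=\sum n_i$. By Pieri's rule, $e_{\mathbf n}s_\lambda$ is the sum of the $s_\mu$ obtained by moving $n_i$ distinct beads of each colour $i$ forward by $d$.

Write $\beta_t(\lambda)=\lambda_{t+1}+\lambda_{t+2}+\cdots$. For partitions of the same size, $\mu\trianglelefteq\lambda$ means that $\beta_t(\mu)\ge\beta_t(\lambda)$ for all $t$. If $|\mathbf n|=t$, put $\beta_{\mathbf n}(\lambda)=|\lambda|-\binom{t+1}2-\Sigma$, where $\Sigma$ is the sum over all $i$ of the positions of the $n_i$ largest beads of colour $i$. If $\lambda$ has core $\kappa$, then
$$\beta_t(\lambda)\le\beta_{\mathbf n}(\lambda)=\beta_{\mathbf n}(\kappa)+d\sum_i\beta_{n_i}(\lambda^{(i)}).\tag{2.1}$$
Equality holds if $\mathbf n$ records the colours of the $t$ largest beads.

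We recall some facts from [Ja] and [BDK]. The simple modules $S_\lambda$ are self-dual. Their projective covers $P_\lambda$ contain $\chi_\lambda$ once, and otherwise only unipotent characters $\chi_\mu$ with $\mu\triangleleft\lambda$. The module $P_\lambda$ is a summand of the degenerate Gelfand–Graev module of type $\lambda'$. The permutation module $M^\eta$ on flags of type $\eta$ contains $\chi_\eta$ once, and otherwise only $\chi_\nu$ with $\nu\triangleright\eta$. A class in the Grothendieck group of projectives is determined by its unipotent constituents.

A perfect complex $X$ *involves* $\lambda$ if $P_\lambda$ appears in its minimal representative. We write $\beta_t(X)$ for the least value of $\beta_t$ on the partitions involved. If $\langle X,M^\eta\rangle\ne0$, then $X$ involves some $\nu\trianglerighteq\eta$. If $\eta$ is maximal among the partitions involved, then $k\otimes^L\langle X,M^\eta\rangle$ counts the copies of $P_\eta$ in $X$.

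## 3. Deligne–Lusztig Varieties

Let $V=\bar{\mathbb F}_q^{\,n}$, with its standard Frobenius map $F$. Let $\mathbf a$ be a composition of $m\le n/d$, and let $U^\pm_{\mathbf a}$ be the upper and lower block unitriangular groups. Consider an $n\times m$ matrix $v$ and an $m\times n$ matrix $\varphi$ with
$$\varphi v\in U^-_{\mathbf a},\qquad \varphi F^i(v)=0\quad(0<i<d),\qquad \varphi F^d(v)\in U^+_{\mathbf a}.$$
The columns of $v,\dots,F^{d-1}v$ are then independent. The space $V_0=\ker\varphi/\langle Fv,\dots,F^{d-1}v\rangle$ has dimension $n-dm$, and carries the Frobenius map
$$F_0z=Fz-F^d(v)\,(\varphi F^dv)^{-1}\varphi Fz.$$
Let $Y_{\mathbf a}$ be the variety of triples $(v,\varphi,f)$, where $f$ is an $F_0$-fixed basis of $V_0$. It carries commuting actions of $G_n$ and $H_{\mathbf a}\times G_{n-dm}$. Let $Z_{\mathbf a}$ be the same variety with $(n,d,q)$ replaced by $(m,1,Q)$.

After perfection, which does not affect cohomology, we have
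$$Y_{(\mathbf a,\mathbf a')}\cong Y_{\mathbf a}\times_{G_{n-dm}}Y_{\mathbf a'},\qquad Y_{\mathbf a}\cong Y_m\times_{H_m}Z_{\mathbf a}.\tag{3.1}$$
The second isomorphism comes from $((v,\varphi),(g,h))\mapsto(vg,h\varphi)$ and Lang's theorem.

For the first, split $v=(v_1,v_2)$ and $\varphi=(\varphi_1;\varphi_2)$. The pair $(v_2,\varphi_2)$ descends to the space $V_0$ of $(v_1,\varphi_1)$, and satisfies the defining equations there. Conversely, $\varphi_2$ is recovered as the lift that kills $F^dv_1$. The matrix $v_2$ is recovered from $\varphi_1F^iv_2=0$ for $0<i<d$, which is a triangular system with a unique solution.

To see that $Y_m$ is a Deligne–Lusztig variety, form the flags
$$\mathcal F:\ \langle v\rangle\subset\dots\subset\langle v,\dots,F^{d-1}v\rangle\subset V,\qquad \mathcal F':\ \langle Fv\rangle\subset\dots\subset\langle Fv,\dots,F^{d-1}v\rangle\subset\ker\varphi\subset V.$$
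They are *framed*: $v$, $\varphi$ and $f$ give bases of their graded pieces. The relative position of $(\mathcal F,\mathcal F')$ moves the first block to the end, and that of $(\mathcal F',F\mathcal F)$ swaps the last two blocks. Thus $Y_m$ is the parabolic variety of a periodic braid in the sense of [DM].

We need one more description. Let $x\in\mathbb C^n$ have the coordinates $z_ie^{2\pi\sqrt{-1}j/d}$ for $0\le j<d$, each with multiplicity $a_i$, and all other coordinates zero. Here the $z_i$ are generic, with $|z_1|\gg|z_2|\gg\cdots$. Order the coordinates by increasing real part, and rotate anticlockwise through $2\pi/d$. The successive changes of order $c_1,c_2,\dots$ define a positive braid $\mathbf b(x)=\cdots\mathbf c_2\mathbf c_1$.

For $\mathbf a=(m)$ this is conjugate to the braid above, since both rotate $d$ blocks around a central one. Conjugate positive periodic braids are related by cyclic shifts, which preserve the cohomology complex [DM]. By transitivity and (3.1), the cohomology complex of $Y_{\mathbf a}$ is therefore that of the variety of $\mathbf b(x)$.

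Let $\mathcal R_{\mathbf a}$ and $\mathcal Z_{\mathbf a}$ be the induction functors given by $R\Gamma_c[\dim]$ of $Y_{\mathbf a}$ and $Z_{\mathbf a}$. A superscript $\vee$ means that $R\Gamma$ replaces $R\Gamma_c$. Define
$$\Lambda^mX=\mathcal R_m(\Gamma_m\boxtimes X),\qquad X_{\mathbf a}=\Lambda^{a_1}\cdots\Lambda^{a_r}P_\kappa.$$
By (3.1), $C$ is the dual of $\bigoplus X_{\mathbf a}$, shifted by $[-\dim Y_{(1^w)}]$.

The next result is Conjecture A of Dudas, in the sense of the conjectural description of $X_{n,d}$ in [Du, §1]. It follows from [Du, §3] and [BDR, Theorem B].

**Theorem 3.1** (Dudas; Bonnafé–Dudas–Rouquier). *The space $H_c^*(Y_1,K)^{H_1}\otimes_{G_{n-d}}\chi_\lambda$ is the sum of the $\chi_\mu$, where $\mu$ arises from $\lambda$ by moving a bead from $b$ to $b+d$. Such a $\chi_\mu$ occurs once, in degree $2\dim Y_1-\pi(\mu)+\pi(\lambda)$, and $F$ acts on it by $q^{n+b}$.*

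Let $V(\lambda,\mu)$ be the multiplicity space of $\chi_\mu$ in $H_c^*(Y_{(1^m)},K)^{H_1^m}\otimes\chi_\lambda$. By (3.1) it lies in a single degree, and has a basis indexed by the sequences of $m$ bead moves from $\lambda$ to $\mu$.

The cohomology of $Z_{(1^m)}/H_1^m$ contains every unipotent character of $H_m$, and the Steinberg character occurs once, in the middle degree. So (3.1) embeds the multiplicity spaces for $Y_m$ in $V(\lambda,\mu)$. In particular, $\chi_\lambda$ occurs in $X_{\mathbf a}$ only in degree $\dim Y_{(1^w)}-\pi(\lambda)$, and in $C$ only in degree $\pi(\lambda)$.

There is therefore no cancellation in the usual formula for Lusztig induction [FS]. For a summand $X$ of some $X_{\mathbf a}$, let $[X]=\sum m_\lambda s_\lambda$, where $m_\lambda$ is the multiplicity of $\chi_\lambda$ in its cohomology. Then
$$[\Lambda^mX]=\sum_{|\mathbf n|=m}e_{\mathbf n}[X].\tag{3.2}$$

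## 4. Perverse Equivalences

An equivalence $\Phi:D^b(B)\to D^b(A)$ is *perverse relative to the dominance order*, with perversity function $\pi$, if the simple $A$-modules can be labelled $T_\lambda$ so that the following holds. The cohomology of $\Phi(S_\lambda)$ has $T_\lambda$ as a composition factor exactly once, in degree $-\pi(\lambda)$, and every other factor $T_\mu$ has $\mu\triangleright\lambda$. (See [CR2] and [Ro].)

In [Cr1] the order is instead given by the values of $\pi$. Our version implies that one whenever $\pi$ is strictly decreasing for dominance on the block, for example if $w=1$ or $d\le2$.

**Lemma 4.1.** *Let $\bigoplus_\lambda C_\lambda$ be a tilting complex for $B$. Suppose that $C_\lambda$ involves only partitions $\mu\trianglelefteq\lambda$, and that $\chi_\lambda$ occurs once in its cohomology, in degree $\pi(\lambda)$. Then the associated equivalence is perverse, with perversity function $\pi$.*

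*Proof.* It suffices to show that $P_\lambda$ occurs exactly once in $C_\lambda$, since the character $\chi_\lambda$ then fixes its degree. We work over $k$, and use induction along a linear refinement of dominance.

By induction, the earlier $C_\mu$ and the earlier $P_\mu$ generate the same thick subcategory $\mathcal J$. By silting reduction [IY], $C_\lambda$ has no self-extensions of positive degree in the quotient by $\mathcal J$.

Let $a\le b$ be the extreme degrees in which $P_\lambda$ occurs. In the quotient, truncation gives maps $C_\lambda\to P_\lambda[-a]$ and $P_\lambda[-b]\to C_\lambda$. Their composite $C_\lambda\to C_\lambda[b-a]$ is non-zero, as one sees by applying $R\mathrm{Hom}(-,S_\lambda)$. Hence $a=b$, and the multiplicity of $\chi_\lambda$ shows that there is only one copy. ∎

## 5. Relationship to Previous Work

The cyclic case begun in [Cr1] is continued in [Cr2] and [CDR]. Chuang and Rouquier [CR1] proved Broué's conjecture for $G_n$ by composing many equivalences; the composite is not shown there to be perverse. In characteristic zero the cohomology is given by Theorem 3.1.

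Eteve [Et] recently proved that the self-extensions of the Deligne–Lusztig complex of a suitable root of the full twist lie in degree zero, and also treated certain parabolic varieties. Section 7 follows his strategy of reducing to supports in the Hecke category. We need a version with arbitrary cores, two different Levi subgroups and Gelfand–Graev coefficients, so we give a proof.

The stabilizer argument in Section 6 is the classical one for Whittaker models. The operators in Section 8 are those of Broué–Michel [BM] and Digne–Michel [DM], and the splitting argument at the end of Section 10 is modelled on Puig's for source algebras. The principal new step is the triangularity theorem in Section 9.

## 6. Permutation Modules

In this section we control the partitions involved in $\Lambda^mX$ by pairing it with permutation modules.

**Proposition 6.1.** *Let $X$ be a perfect complex and $\eta$ a partition.*

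1. *Every partition involved in $\Lambda^mX$ is dominated by $\nu+(d^m)$, for some $\nu$ involved in $X$.*
2. *If $\beta_m(X)\ge\beta_m(\eta)$, then $\langle\Lambda^mX,M^\eta\rangle\cong\langle X,M^{\eta-(d^m)}\rangle$ up to shift. The right side is zero if $\eta_m<d$.*

*Proof.* Write $V=E_1\oplus\dots\oplus E_d\oplus E_0$, with $\dim E_j=m$ for $j>0$, and twist $F$ so that it permutes $E_1,\dots,E_d$ cyclically. Let $\mathbf M$ be the block diagonal Levi subgroup. Let $\mathbf P_0$ and $\mathbf P_1$ be the parabolic subgroups for the orders $(E_1,\dots,E_d,E_0)$ and $(E_2,\dots,E_d,E_0,E_1)$, and put $\mathbf P_2=F(\mathbf P_0)$.

Let $\mathbf U_i$ be the product of the unipotent radical of $\mathbf P_i$ with the unitriangular groups of $E_1,\dots,E_d$. Let $\psi$ be the sum of the superdiagonal entries in these $d$ blocks, and $\mathcal L_\psi$ the associated Artin–Schreier sheaf.

Up to an affine fibration, $Y_m$ is given by $g^{-1}F(g)=u_0u_1$, with the $u_i$ in the unipotent radicals. By Lang's theorem, applying the Gelfand–Graev idempotent amounts to letting $u_i$ range over $\mathbf U_i$ and using the coefficients $\mathcal L_\psi$. Dividing by $G_n$ gives, up to shift,
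$$\langle\Lambda^mX,M^\eta\rangle\cong\langle X,R\Gamma_c(\mathcal V,\mathcal L_\psi)\rangle,\qquad \mathcal V=\{(u_0,u_1,W):W=u_0u_1F(W)\},$$
where $W$ runs over flags of type $\eta$.

Put $W'=u_0^{-1}W$. Each $\mathbf P_i$ determines an associated graded flag $\mathrm{gr}_iW'$, consisting of one flag in each $E_j$. Stratify $\mathcal V$ by the types of these flags for $i=0,1$.

Suppose that a stratum contributes. Its pairing with some $P_\nu$ involved in $X$ is then non-zero, and hence so is its pairing with the degenerate Gelfand–Graev module of type $\nu'$. The latter pairing is computed by enlarging $\mathbf U_i$ and $\psi$ in the block $E_0$.

For fixed $W$ and $W'$, the element $u_i$ runs over a coset of the stabilizer of $W'$ in $\mathbf U_i$. So $\psi$ must vanish on these stabilizers. Now a coordinate flag is fixed by the root subgroup $(j,j+1)$ unless basis vector $j+1$ enters the flag strictly before basis vector $j$. Thus the vectors in any one Whittaker block enter at distinct steps.

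For each $i$, the type in $E_j$ (for $j>0$) is therefore the indicator function of an $m$-element set $I_j$. The type $\gamma=\eta-\sum_j1_{I_j}$ in $E_0$ is the vector of row sums of a $0$–$1$ matrix with column sums $\nu'$. It follows that $\nu$ dominates the decreasing rearrangement of $\gamma$.

This gives $\eta\trianglelefteq\nu+(d^m)$. Taking $\eta$ maximal among the partitions involved in $\Lambda^mX$ proves (1). It also gives
$$\beta_m(\nu)\le\beta_m(\eta)-\sum_j\bigl|I_j\setminus\{1,\dots,m\}\bigr|.$$
So in (2) the only contributing stratum has $I_j=\{1,\dots,m\}$, for all $j$ and both values of $i$.

If two associated graded flags of the same flag have the same type, then they are equal: their Plücker vectors are the same weight component under $Z(\mathbf M)$. On our stratum, therefore, $\mathrm{gr}_0W'=\mathrm{gr}_1W'$ and $\mathrm{gr}_1F(W)=F(\mathrm{gr}_0W)$. Passing to associated gradeds maps the stratum to the analogue of $\mathcal V$ for $\mathbf M$.

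This map is an iterated affine bundle. Indeed, the flags with a given associated graded for two parabolic subgroups form a linear subspace of a torus-stable big cell. Once $W$ and $W'$ are chosen, the $u_i$ range over cosets of connected unipotent groups.

Finally, the base computes $\langle\Gamma_m,M^{(1^m)}\rangle\otimes M^{\eta-(d^m)}$, and the first factor is $\mathcal O$. ∎

**Corollary 6.2.** *The complexes $\mathcal Z_{\mathbf a}(\Gamma_{\mathbf a})$ generate the perfect complexes for the principal block of $H_m$.*

*Proof.* Apply the proposition repeatedly, with $Q$ in place of $q$, so that $d=1$. The complex for $\mathbf a=\lambda'$ involves only partitions $\mu\trianglelefteq\lambda$, and contains $P_\lambda$ exactly once. ∎

## 7. The Tilting Property

We use the equivariant Hecke category over $k$, on pairs of Borel subgroups, as in [BDR, §§1–2]. Convolution is written as juxtaposition. The objects $\Delta_u$ and $\nabla_u$ are the two extensions of $k[l(u)]$ from the orbit of $u$, and both families satisfy the braid relations.

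For a simple reflection $s$ we have $\nabla_s=\Delta_s^{-1}$, and these two objects agree modulo shifts of $\Delta_1$. Both agree with $\Delta_1$ modulo the constant sheaf $I_s$ on the orbit closure. The object $\Delta_s^2$ is an extension of $\Delta_s$, $\Delta_s[-1]$ and $\Delta_1$.

Let $\operatorname{ch}(\mathcal A)$ be the cohomology of $\mathcal A$ along the graph of $F$. Let $L$ be the Levi subgroup of $x$, and let $\mathcal A$ be an object for $L$. Transitivity and duality give
$$\operatorname{ch}(\mathcal A\Delta_{\mathbf b(x)})=\mathcal R_{\mathbf a}\operatorname{ch}_L(\mathcal A),\qquad \operatorname{ch}(\mathcal A\nabla_{\mathbf b(x)})=\mathcal R^\vee_{\mathbf a}\operatorname{ch}_L(\mathcal A).\tag{7.1}$$

**Lemma 7.1.** *Consider a product of general linear groups permuted by $F$, with Gelfand–Graev module $\Gamma$.*

1. *If $\mathcal A$ is a product of objects $\Delta_s$ and $\nabla_s$, then $\langle\Gamma,\operatorname{ch}\mathcal A\rangle=k$, in degree zero.*
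2. *Each $\operatorname{ch}\Delta_z$ has cohomology only in non-negative degrees.*
3. *If $N$ is perfect and every $\langle\operatorname{ch}\Delta_v,N\rangle$ lies in non-negative degrees, then so does $N$.*

*Proof.* (1) The pairing is the compactly supported cohomology of $\mathcal L_\psi(u)\otimes\mathcal A(\mathbf B,uF\mathbf B)$, over a maximal unipotent subgroup $U$ and the flag variety. If $\mathcal A=\mathcal A'I_s$, the second factor is constant along cosets of the intersection of $U$ with a parabolic subgroup that is not a Borel subgroup. The character $\psi$ is non-trivial on this intersection, so the pairing vanishes. We may thus remove the factors of $\mathcal A$ one at a time.

(2) Cyclic shifts and the filtration of $\Delta_s^2$ reduce us to elements of minimal length in their class [GP]. In type $A$ we may take these to be twisted Coxeter elements of standard parabolic subgroups, and their varieties are affine.

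(3) Let $S$ be a simple submodule of the lowest cohomology group $H^j(N)$. Let $\Theta_v=R\Gamma_c(Y(v))[l(v)]\otimes^L-$ be Deligne–Lusztig restriction to the principal block of the torus. The Coxeter elements just mentioned meet every class, so $\Theta_vS\neq0$ for one of them. Choose such a $v$ minimal in the Bruhat order.

By [BR, §8], minimality means that $\Theta_vS$ is unchanged when $R\Gamma$ replaces $R\Gamma_c$. As $Y(v)$ is affine, $\Theta_v$ is left exact and $\Theta_vS$ lies in degree zero. Hence $H^j(\Theta_vN)\ne0$.

Now $\Theta_vN$ is perfect over a local algebra. Its derived coinvariants, which are $\langle\operatorname{ch}\Delta_v,N\rangle$, are therefore non-zero in degree $j$. ∎

Next let $y$ be the point attached to a second composition $\mathbf a'$, with Levi subgroup $M$. Let $\mathbf b^*(y)$ be the reverse of $\mathbf b(y)$. For $u$ minimal in $uW_M$, the restriction of $\mathcal A\Delta_u\Delta_{\mathbf b^*(y)}$ to the orbits in $uW_M$ has the form $\Delta_u\mathcal N_u$, where $\mathcal N_u$ is an object for $M$.

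**Lemma 7.2.** *The complex $\langle\operatorname{ch}\mathcal A,\mathcal R_{\mathbf a'}E\rangle$ has a finite filtration with pieces $\langle\operatorname{ch}_M\mathcal N_u,E\rangle$.*

*Proof.* We compute on the quotient by $G_n$ of the product of the variety of $\mathbf b(y)$ with the flag variety. By Lang's theorem, this quotient classifies the following data, modulo the unipotent radical $U$ of the stabilizer of the standard framed flag $\mathcal F_0$:

- a chain of framed flags $\mathcal F_0,\dots,\mathcal F_r$ of type $\mathbf b(y)$;
- an element $g$ with $g\mathcal F_0=\mathcal F_r$;
- a Borel subgroup $\mathbf B$.

The coefficient sheaf is $\mathcal A(\mathbf B,gF\mathbf B)[l(\mathbf b(y))]$.

Stratify by the position $u$ of $\mathbf B$ relative to $\mathcal F_0$, and project $\mathbf B$ to a Borel subgroup $\mathbf B_1$ of $M$. As $g$ varies, $gF\mathbf B$ runs over the Borel subgroups in position $u$ to the refinement of $\mathcal F_r$ given by $F\mathbf B_1$. Integrating over these and over the chain is convolution with $\Delta_u\Delta_{\mathbf b^*(y)}$, so gives $\mathcal N_u(\mathbf B_1,F\mathbf B_1)$.

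There is no extra shift. The fibres of $g\mapsto gF\mathbf B$ and $\mathbf B\mapsto\mathbf B_1$ are affine spaces of dimensions $\dim U-l(u)$ and $l(u)$, and we divide by $U$. ∎

**Theorem 7.3.** *The complexes $X_{\mathbf a}$, for $\mathbf a$ a composition of $w$, lie in $B$, and their sum is a tilting complex for $B$.*

*Proof.* We use induction on $n$, the case $w=0$ being clear. By induction and Corollary 6.2, the image of $\mathcal R_m$ in $G_{|\kappa|}$ is generated by complexes in blocks of positive weight. Hence
$$\mathcal R_m\text{ and }\mathcal R_m^\vee\text{ have no component in the block of }P_\kappa\qquad(m\geq1).\tag{7.2}$$

**Step 1: reduction to the Hecke category.** We first show that $R\mathrm{Hom}(X_{\mathbf a},X_{\mathbf a'})$ lies in degree zero over $k$. By duality it suffices to exclude negative degrees. By adjunction, (7.1) and Lemma 7.1(3), it is enough to do this for
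$$\langle\operatorname{ch}(\Delta_v\nabla_{\mathbf b(x)}),X_{\mathbf a'}\rangle\qquad(v\in W_L).$$
We apply Lemma 7.2.

**Step 2: a monotone quantity.** Rotate $x$ and $y$ together, choosing them so that their orders never change at the same moment. At each moment list their coordinates by increasing real part, and put
$$\omega(u)=\sum_i\operatorname{Im}\bigl(x_{u(i)}\overline{y_i}\bigr).$$
This is constant on double cosets and between crossings. It is the same function at the end of the rotation as at the start.

A crossing in $x$ multiplies on the left by $\nabla_s$, and one in $y$ multiplies on the right by $\Delta_s$. Each replaces $\Delta_u$ by a *main term*, $\Delta_{su}$ or $\Delta_{us}$, which preserves the matching of coordinates and hence $\omega$. It may also produce shifts of $\Delta_u$. This happens for $\nabla_s\Delta_u$ only if $su>u$, and for $\Delta_u\Delta_s$ only if $us<u$.

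Suppose that $a$ overtakes $a'$ in $x$, so that $\operatorname{Im}a<\operatorname{Im}a'$, and that these are matched with $b,b'$ in $y$. The extra term changes $\omega$ by
$$(\operatorname{Im}a'-\operatorname{Im}a)(\operatorname{Re}b-\operatorname{Re}b').$$
Since $su>u$, this is negative unless $b=b'$. If instead $b$ overtakes $b'$, the change is
$$-(\operatorname{Re}a-\operatorname{Re}a')(\operatorname{Im}b'-\operatorname{Im}b).$$
Since $us<u$, this is negative unless $a=a'$. Thus $\omega$ never increases.

Start with $u_0$ minimal in its double coset, and work modulo terms with smaller $\omega$. In the exceptional case $b=b'$, the factor passes through exactly, as $\nabla_s\Delta_u=\Delta_u\nabla_{s'}$ with $s'\in W_M$. In the case $a=a'$ it passes through as $\Delta_u\Delta_s=\Delta_{s'}\Delta_u$ with $s'\in W_L$. The braid relations move such factors past later crossings of blocks. We obtain
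$$\nabla_{\mathbf b(x)}\Delta_{u_0}\Delta_{\mathbf b^*(y)}\equiv\Delta_{\mathbf p}\Delta_{u_0'}\nabla_{\mathbf e}.$$
Here $\mathbf p$ is a positive braid for $W_L$, and $u_0'$ is minimal in its double coset. The braid $\mathbf e$ records the crossings among those coordinates of $x$ that are matched with a common block of $M$.

**Step 3: the surviving terms.** Write $u=u_1u_0$ with $u_1\in W_L$. The factor $\Delta_{u_1}$ moves past $\nabla_{\mathbf b(x)}$, remaining in $W_L$. A positive braid for $W_L$ is an extension of objects $\Delta_z[-j]$ with $z\in W_L$ and $j\ge0$.

Hence $\mathcal N_u=0$ unless $u_0'=u_0$. In that case $\mathcal N_u$ is an extension of objects $\Delta_z\nabla_{\mathbf e}[-j]$, with $j\geq0$ and $z\in W_M\cap u_0^{-1}W_Lu_0$.

Pair such an object with $\Gamma_{\mathbf a'}\boxtimes P_\kappa$. The Gelfand–Graev factors contribute $k$, by Lemma 7.1(1). Let $x'$ be the multiset of coordinates of $x$ matched with the core block of $M$. Since $u_0'=u_0$, it is invariant under the rotation, and the part of $\mathbf e$ in this block is $\mathbf b(x')$.

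If $x'\ne0$, the core factor contributes zero, by (7.1) and (7.2). If $x'=0$, it contributes only in non-negative degrees, by Lemma 7.1(2). This proves the vanishing. It follows that over $\mathcal O$ the complex $R\mathrm{Hom}(X_{\mathbf a},X_{\mathbf a'})$ is a free module in degree zero.

**Step 4: generation.** A component of $X_{\mathbf a}$ outside $B$ has zero character, by (3.2). Its endomorphism ring is then free of rank zero, so the component vanishes.

Consider the functor $\mathcal R=\mathcal R_w(-\boxtimes P_\kappa)$ from the principal block of $H_w$ to $B$. Its left and right adjoints agree. The composite $\mathrm{id}\to\mathcal R\mathcal R^*\to\mathrm{id}$ is the central element of $B$ whose value on a character $\chi$ is
$$\frac{|G_n|}{\chi(1)}\sum_\theta(\mathcal R\theta,\chi)\frac{\theta(1)}{|H_w|}.$$
Take $\chi=\chi_\lambda$, where $\lambda$ has $d$-quotient $((w),\varnothing,\dots,\varnothing)$. Only the trivial $\theta$ contributes, with multiplicity $\pm1$, and the value is a unit by the hook formula. So the central element is invertible.

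Every perfect complex for $B$ is therefore a summand of one in the image of $\mathcal R$. Corollary 6.2 and (3.1) complete the proof. ∎

Let $\mathcal T$ be the additive category of summands of the $X_{\mathbf a}$, over all weights, with $\kappa$ fixed. It is stable under every $\Lambda^m$. The indecomposable summands of a tilting complex form a basis of the Grothendieck group, so
$$\text{an object }X\text{ of }\mathcal T\text{ is determined up to isomorphism by }[X].\tag{7.3}$$

## 8. Separating the Colours

We now realize each term of (3.2) by a direct summand.

By (3.1), $Y_{(1^m)}$ has commuting partial Frobenius maps $x_1,\dots,x_m$, numbered from the outermost factor. Put $L_i=q^{-n}Q^{i-1}x_i$. By Theorem 3.1, $L_i$ acts on a basis vector of $V(\lambda,\mu)$ by $q^{b_i}$, where $b_i$ is the initial position of the bead moved by the $i$th factor.

Next define an automorphism of the perfection of $Y_{(1,1)}$, fixing $f$, by
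$$S(v_1,v_2;\varphi_1,\varphi_2)=(v_2-\gamma v_1,\ v_1;\ \varphi_2-\alpha\varphi_1,\ \varphi_1),\qquad \alpha=\varphi_2v_1,\quad \gamma^Q=\varphi_1F^dv_2.$$
Let $T_i$ be the operator on cohomology induced by $S^{-1}$ in factors $i$ and $i+1$.

These operators come from $Z_{(1^m)}/H_1^m$, the variety of the full twist for $H_m$, where they are the operators of [BM]. On $V(\lambda,\mu)$ they therefore satisfy the braid relations and $(T_i-Q)(T_i+1)=0$. Also, $T_i$ commutes with $L_j$ for $j\ne i,i+1$.

Substituting in the definitions shows that $\rho=x_2S^{-1}$ is the map
$$(v_1,v_2;\varphi_1,\varphi_2;f)\longmapsto\bigl(v_2,Fv_1;\ \varphi_2,F\varphi_1;\ Ff-F^d(v_2)\,\varphi_2Ff\bigr).$$
Since $F_0f=f$, we get $\rho^2=F=x_1x_2$. Thus
$$T_iL_{i+1}T_i=QL_i.\tag{8.1}$$

For $Z_{(1^m)}$ itself, the eigenvalues of the $L_i$ identify the multiplicity space of $\chi_\nu$ with the Specht module for $\nu$. So the projector $\varepsilon$ onto the Steinberg part is the sign idempotent. By (3.1), the multiplicity space for $\Lambda^m$ is $\varepsilon V(\lambda,\mu)$.

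**Lemma 8.1.** *For $0<j<m$ there are natural transformations $\mathsf s:\Lambda^m\to\Lambda^{m-j}\Lambda^j$ and $\mathsf m:\Lambda^{m-j}\Lambda^j\to\Lambda^m$ with the following property. On the unipotent multiplicity spaces, $\mathsf s$ is an isomorphism onto the image of $\varepsilon$, and $\mathsf s\mathsf m$ is a unit multiple of $\binom mj_Q\varepsilon$.*

*Proof.* Put $\mathbf a=(m-j,j)$, and let $N$ be the image of $\Gamma_m$ under the adjoint of $\mathcal Z_{\mathbf a}$. By (7.1) and Lemma 7.1(1) and (3), both $k\otimes^LN$ and its dual lie in non-negative degrees. So $N$ is a projective module.

Lemma 7.1(1) also shows that the only unipotent constituent of $N$ is the Steinberg character, once. Hence $N\cong\Gamma_{\mathbf a}$, and
$$\operatorname{Hom}(\mathcal Z_{\mathbf a}\Gamma_{\mathbf a},\Gamma_m)\cong\operatorname{End}(\Gamma_{\mathbf a}).$$
Let $\mathsf m$ correspond to the identity. Then $\mathsf m1_{\rm St}$ corresponds to the Steinberg idempotent of $K\operatorname{End}(\Gamma_{\mathbf a})$.

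Since $\tau$ takes values in $\mathcal O$, a scalar multiple of that idempotent can be integral only if the scalar is divisible by $|H_{\mathbf a}|$. By duality there is therefore a map $\mathsf s:\Gamma_m\to\mathcal Z_{\mathbf a}\Gamma_{\mathbf a}$ with $\tau(\mathsf m\mathsf s1_{\rm St})=|H_{\mathbf a}|^{-1}$.

So $\mathsf m\mathsf s$ acts on the Steinberg character by a unit times $|H_m|/|H_{\mathbf a}|$, which is a unit times $\binom mj_Q$. Now apply $\mathcal R_m$. ∎

**Proposition 8.2.** *For $|\mathbf n|=m$ there is a natural endomorphism $y_{\mathbf n}$ of $\Lambda^m$ that acts by a scalar on each $\varepsilon V(\lambda,\mu)$. Its residue in $k$ is $1$ if the beads moved have colours $\mathbf n$, and $0$ otherwise.*

*Proof.* Choose the Gelfand–Graev character of $H_j$ to be invariant under field automorphisms. Then $F$ induces an automorphism $F_j$ of $\Lambda^j$.

On unipotent multiplicity spaces, $F_j$ agrees up to a fixed unit with the Frobenius map of $Y_{(1^j)}$. Indeed, both come from $F$ on $Y_j$ together with an extension of the Steinberg module to $H_j\rtimes\langle F\rangle$ that preserves a lattice.

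Put $y_j=\mathsf m\circ F_j\circ\mathsf s$ for $j<m$, with $F_j$ acting on the inner factor, and put $y_m=F_m$. Up to a fixed unit, $y_j$ acts as
$$\binom mj_Q\,\varepsilon L_{m-j+1}\cdots L_m\varepsilon.$$
By (8.1), replacing $L_{i+1}$ by $L_i$ in a square-free monomial not containing $L_i$ multiplies its compression by $\varepsilon$ by $Q^{-1}$. So the expression above is a power of $Q$ times $\varepsilon\,e_j(L_1,\dots,L_m)\,\varepsilon$.

Hence $y_j$ acts by a fixed unit times $e_j(q^{b_1},\dots,q^{b_m})$. As $q$ has order $d$ in $k$, the residues of these scalars determine, and are determined by, the multiset of colours. Take $y_{\mathbf n}$ to be an interpolating polynomial in the $y_j$. ∎

For $X$ in $\mathcal T$, let $\Lambda^{\mathbf n}X$ be the Fitting summand of $\Lambda^mX$ on which $y_{\mathbf n}$ is invertible. Then $[\Lambda^{\mathbf n}X]=e_{\mathbf n}[X]$. By (7.3), we have $\Lambda^mX\cong\bigoplus_{|\mathbf n|=m}\Lambda^{\mathbf n}X$, and every identity between products of the $e_{\mathbf n}$ gives an isomorphism of complexes.

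## 9. Triangularity

For $\lambda$ with core $\kappa$, define $X(\lambda)$ by applying to $P_\kappa$ one operator $\Lambda^{\mathbf n}$ for each column of the $d$-quotient. For a column of length $m$ in $\lambda^{(i)}$, take $n_i=m$ and all other entries zero. Then $[X(\lambda)]$ contains $s_\lambda$ exactly once.

We must show that $X(\lambda)$ involves only partitions dominated by $\lambda$. Characters alone cannot show this, since they do not detect torsion.

**Lemma 9.1.** *Let $X\neq0$ lie in $\mathcal T$, in a single block, and let $t\ge1$.*

1. *We have $\beta_t(\Lambda^mX)\ge\beta_t(X)+d\max(m-t,0)$, with equality if $m=t$.*
2. *If $|\mathbf n|=t$ and $\beta_t(\Lambda^{\mathbf n}X)=\beta_t(X)$, then $\beta_t(X)\ge\beta_{\mathbf n}(\kappa)$.*

*Proof.* Put $\beta=\beta_t(X)$. The inequality in (1) follows from Proposition 6.1(1). For equality, take $\mu$ maximal among the partitions involved in $X$, with $\beta_t(\mu)=\beta$. Then $\langle\Lambda^tX,M^{\mu+(d^t)}\rangle\ne0$ by Proposition 6.1(2).

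For (2), choose $\eta$ with $\beta_t(\eta)=\beta$ and $\langle\Lambda^{\mathbf n}X,M^\eta\rangle\ne0$. The operator $y_{\mathbf n}$ is then not topologically nilpotent on the cohomology of $\langle\Lambda^tX,M^\eta\rangle$. By naturality, the same holds on $\langle\Lambda^tP_\nu,M^\eta\rangle$ for some $\nu$ involved in $X$.

By Proposition 6.1(2), this last complex is a free module in a single degree. So $y_{\mathbf n}$ has a unit eigenvalue on it over $K$. There are therefore constituents $\chi_\xi$ of $P_\nu$ and $\chi_\zeta$ of $M^\eta$ such that $\zeta$ arises from $\xi$ by moving $t$ distinct beads, with colours $\mathbf n$. Now
$$\beta\le\beta_t(\nu)\le\beta_t(\xi)\le\beta_t(\zeta)\le\beta_t(\eta)=\beta.$$
Thus the sum of the $t$ largest bead positions has increased by $dt$, which forces the beads moved to be the $t$ largest of $\xi$. By (2.1), $\beta=\beta_{\mathbf n}(\xi)\ge\beta_{\mathbf n}(\kappa)$. ∎

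**Theorem 9.2.** *Every partition involved in $X(\lambda)$ is dominated by $\lambda$.*

*Proof.* Fix $t\geq1$ and put $\beta=\beta_t(X(\lambda))$. We must show that $\beta\ge\beta_t(\lambda)$.

By Lemma 9.1(1), applying any power of $\Lambda^t$ leaves $\beta_t$ equal to $\beta$. Expand such a power into products of the $\Lambda^{\mathbf n}$. These commute and never decrease $\beta_t$, and there are only finitely many $\mathbf n$ with $|\mathbf n|=t$. So for one of them
$$\beta_t\bigl((\Lambda^{\mathbf n})^NX(\lambda)\bigr)=\beta\qquad\text{for all }N.$$

Call a column of $\lambda^{(i)}$ *long* if its length $m$ exceeds $n_i$, and let $c$ be the total number of long columns. Define $X_1$ in the same way as $X(\lambda)$, but with every long column shortened to length $n_i$.

A long column can be exchanged with the colour-$i$ part of one factor $e_{\mathbf n}$. This leaves a column of length $n_i$, together with a factor $e_{\mathbf n'}$ with $|\mathbf n'|=t+m-n_i$. Hence, by (7.3), the complex $(\Lambda^{\mathbf n})^{N+c}X(\lambda)$ is a summand of
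$$\Bigl(\prod_{\text{long columns}}\Lambda^{t+m-n_i}\Bigr)(\Lambda^{\mathbf n})^NX_1.$$
Lemma 9.1(1) now gives
$$\beta\ \ge\ \beta_t\bigl((\Lambda^{\mathbf n})^NX_1\bigr)+d\sum_i\beta_{n_i}(\lambda^{(i)}).$$

The first term on the right is non-decreasing in $N$ and bounded, so it is eventually constant. By Lemma 9.1(2), its eventual value is at least $\beta_{\mathbf n}(\kappa)$. Using (2.1), we conclude that $\beta\ge\beta_{\mathbf n}(\lambda)\ge\beta_t(\lambda)$. ∎

*Proof of Theorem 1.2.* The complex $C$ is tilting, by Theorem 7.3 and duality. Take the indecomposable summand of $X(\lambda)$ containing $\chi_\lambda$, dualize it, and shift it as in Section 3. This gives a summand $C_\lambda$ of $C$ containing $\chi_\lambda$ once, in degree $\pi(\lambda)$.

By Theorem 9.2, $\lambda$ is the unique maximal partition involved in $C_\lambda$. The $C_\lambda$ are therefore pairwise non-isomorphic. Their number is the number of simple $B$-modules, so they are all of the indecomposable summands of $C$. Lemma 4.1 now applies. ∎

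## 10. The Endomorphism Ring

It remains to prove Theorem 1.3. We may work with the $X_{\mathbf a}$ instead of their duals, since the algebras in the statement are isomorphic to their opposites.

Let $E=\operatorname{End}(X_{(1^w)})$, let $D$ be the Sylow $\ell$-subgroup of $H_1^w$, and let $W=C_d\wr S_w$. The operators $x_i$ and $T_i$ are units of $E$ that normalize $D$. Their products give, for each $\sigma\in W$, a unit $a_\sigma$ inducing $\sigma$ on $D$.

**Lemma 10.1.** *The $a_\sigma$ form a basis of $E$ over $\mathcal OD$. The unipotent quotient $\mathcal H$ of $E$ is a symmetric order whose Schur elements are $\pm|G_n|/(|D|\chi_\lambda(1))$.*

*Proof.* Put $\bar\tau(a)=\sum_{z\in D}\tau(az)$. The degree formula for Lusztig induction shows that $\bar\tau(1)$ is a unit.

If a unit $a$ induces $\sigma\ne1$ on $D$, then $\tau(az)$ is constant on the cosets of the non-trivial group $[\sigma,D]$. So $\bar\tau(a)$ is divisible by $\ell$. The $\mathcal OD$-valued pairing $(a,b)\mapsto\sum_z\tau(abz^{-1})z$ therefore has an invertible Gram matrix on the $a_\sigma$ and their inverses.

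It follows that $\bigoplus\mathcal ODa_\sigma$ is a direct summand of $E$. By the Mackey formula for characters, $E$ has rank $|D||W|$, so the two are equal. Finally, $\bar\tau$ factors through $\mathcal H$, where it is a symmetrizing form with the stated Schur elements. ∎

*Proof of Theorem 1.3(1).* Fix $\mathbf n$ with $|\mathbf n|=w$. Let $1_{\mathbf n}\in\mathcal H$ be the idempotent, a polynomial in the $L_j$, that selects the bead sequences whose colours form consecutive runs of lengths $n_0,\dots,n_{d-1}$. Let $\mathcal H_{\mathbf n}$ be the Hecke algebra of $\prod S_{n_i}$ with parameter $Q$.

The $T_j$ within the runs commute with $1_{\mathbf n}$, and give a homomorphism $\mathcal H_{\mathbf n}\to1_{\mathbf n}\mathcal H1_{\mathbf n}$. In each run the innermost $L_j$ is a scalar, and by (8.1) the others are this scalar times Jucys–Murphy elements. Their eigenvalues identify $1_{\mathbf n}V(\kappa,\lambda)$ with the product of the Specht modules for the $\lambda^{(i)}$, when $|\lambda^{(i)}|=n_i$ for all $i$. So the homomorphism is an isomorphism over $K$.

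Both orders are symmetric. By the hook formula, their Schur elements at $\lambda$ are both unit multiples of $\prod_h(Q^h-1)/(Q-1)$, where $h$ runs over the hook lengths of the $d$-quotient. The two orders thus have the same discriminant, and so are equal.

For a tuple $\boldsymbol\alpha$ of compositions of the $n_i$, let $X_{\boldsymbol\alpha}$ be obtained from $P_\kappa$ by applying the corresponding single-colour operators, in the order of the runs. As $\mathbf n$ and $\boldsymbol\alpha$ vary, every indecomposable summand of the tilting complex occurs in some $X_{\boldsymbol\alpha}$. Different $\mathbf n$ have no common unipotent constituent, so we may treat them separately.

Let $X_0$ be the complex for which all parts are $1$. Let $y_{\boldsymbol\alpha}\in\mathcal H_{\mathbf n}$ be the integral antisymmetrizer of the Young subgroup. Iterating Lemma 8.1 gives maps $\mathsf s:X_{\boldsymbol\alpha}\to X_0$ and $\mathsf m:X_0\to X_{\boldsymbol\alpha}$ such that, on unipotent parts, $\mathsf s$ is injective and $\mathsf s\mathsf m$ is a unit multiple of $y_{\boldsymbol\alpha}$.

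Composition with $\mathsf s$ embeds the unipotent quotient of $\operatorname{Hom}(X_0,X_{\boldsymbol\alpha})$ in
$$\mathcal H_{\mathbf n}\cap Ky_{\boldsymbol\alpha}\mathcal H_{\mathbf n}=y_{\boldsymbol\alpha}\mathcal H_{\mathbf n}.$$
The image contains $\mathsf s\mathsf m\mathcal H_{\mathbf n}$, so it is all of $y_{\boldsymbol\alpha}\mathcal H_{\mathbf n}$. Hence the unipotent quotient of $\operatorname{End}(\bigoplus X_{\boldsymbol\alpha})$ embeds in $\operatorname{End}_{\mathcal H_{\mathbf n}}(\bigoplus y_{\boldsymbol\alpha}\mathcal H_{\mathbf n})$, which is Morita equivalent to $\bigotimes_i\mathcal S_Q(n_i)$.

Under this embedding, the maps of Lemma 8.1 become unit multiples of the standard inclusions and relative traces between signed permutation modules. Together with the weight idempotents these generate the Schur algebra: it is generated by divided powers [DuJ], each of which is an inclusion followed by a relative trace. So the embedding is onto. ∎

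*Proof of Theorem 1.3(2).* Suppose that $w<\ell$, so that $\ell\nmid|W|$. By Lemma 10.1, the centralizer $E^D$ is local with residue field $k$. Indeed, for $\sigma\ne1$ the $D$-fixed elements of $\mathcal ODa_\sigma$ lie in $J(\mathcal OD)E\subseteq J(E)$.

A unipotent character with $d$-quotient $((w),\varnothing,\dots,\varnothing)$ occurs once in $X_{(1^w)}$, and so gives a homomorphism $\xi:E\to\mathcal O$. The elements of $\bigcup_\sigma a_\sigma(E^D)^\times$ on which $\xi$ has residue $1$ form an extension of $W$ by a pro-$\ell$ group. This extension splits. By Lemma 10.1, a splitting gives an isomorphism $\mathcal O[D\rtimes W]\cong E$.

This algebra has as many simple modules as $B$, so $X_{(1^w)}$ contains every indecomposable summand of the tilting complex. Hence $A$ is Morita equivalent to $\mathcal O[D\rtimes W]$.

The Brauer correspondent of $B$ is the tensor product of the principal block of $(H_1\rtimes C_d)\wr S_w$ with the defect-zero block of $\chi_\kappa$. It too is Morita equivalent to $\mathcal O[D\rtimes W]$. ∎
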